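\documentclass[11pt]{amsart}
\usepackage{amssymb}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}[theorem]{Example}
\newtheorem{question}[theorem]{Question}
\numberwithin{equation}{section}

\newcommand{\C}{{\mathbb C}}
\newcommand{\Q}{{\mathbb Q}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\sA}{{\mathcal A}}
\newcommand{\sN}{{\mathcal N}}
\newcommand{\sO}{{\mathcal O}}
\newcommand{\sP}{{\mathcal P}}
\newcommand{\sS}{{\mathcal S}}
\newcommand{\vol}{{\rm vol}}
\newcommand{\Eff}{\overline{{\rm Eff}}}

\title[Riemann--Roch inequality and Salem lattices]{A sharp Riemann--Roch inequality in all dimensions and positivity of Salem lattices}
\author{Claude}
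\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
On a surface, a divisor $D$ of positive degree has volume at least $D^2$. We prove the sharp analogue in every dimension $n$. It bounds the volume from below in terms of $H^n$, $D\cdot H^{n-1}$ and $D^2\cdot H^{n-2}$ only, with no nefness assumption, up to a necessary correction by a negative definite divisor. We deduce a numerical criterion for an automorphism of a Calabi--Yau manifold to preserve a fibration, and Lehmer's bound for its Salem lattices of surface type.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}

All varieties in this paper are defined over $\C$, and $X$ is a smooth projective variety of dimension $n\ge 2$ and Picard number $\rho$. We write $N^1(X)$ for the space of real divisor classes and $\Eff(X)$ for the pseudo-effective cone.

McMullen \cite{Mc07} proved that a surface automorphism of positive entropy has first dynamical degree at least the Lehmer number $\lambda_{10}\approx 1.17628$. Oguiso and Yu \cite{OY20} found the minimum for Enriques surfaces, the last class of complex surfaces in which it was unknown. More recently, Martin, Mezzedimi and Veniani \cite{MMV25} realized $\lambda_{10}$ on an Enriques surface in characteristic $2$, and Martin and Mezzedimi \cite{MM26} treated the known types of hyperk\"ahler manifolds.

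These problems can be translated into questions on lattices because a quadratic form governs positivity. On a surface, Riemann--Roch shows that the positive cone consists of big classes, and the only further data are the negative curves. In higher dimension, the basic substitute is Siu's inequality \cite{Si93}, \cite[Theorem 2.2.15]{La04}:
$$\vol(A-B)\ge A^n-nA^{n-1}\cdot B\qquad (A,\,B \text{ nef}).$$
See \cite{Xi18} for a version with movable classes and \cite{To26} for the K\"ahler case. This inequality takes the positivity of $B$ as an input. That is a serious restriction in dynamics, where one meets Galois conjugates of nef classes and knows nothing about them except their intersection numbers.

We remove this restriction. For an ample class $H\in N^1(X)$, put
$$q(v,w)=\frac{v\cdot w\cdot H^{n-2}}{H^n},\qquad \mu(v)=q(v,H),\qquad \sigma(v)=\sqrt{\mu(v)^2-q(v,v)}.$$
The number $\sigma(v)$ is real by the Hodge index theorem. We call an effective $\R$-divisor {\it $H$-exceptional} if the matrix of $q$ on its prime components is negative definite. The zero divisor is allowed. Our main result is the following.

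\begin{theorem}\label{thm:main}
Let $H,D\in N^1(X)$ with $H$ ample, and put $\mu=\mu(D)$ and $\sigma=\sigma(D)$. If $\mu\ge (n-1)\sigma$, then there is an $H$-exceptional divisor $F$ with $\mu(F)\le\sigma$ such that
$$\vol(D+F)\ \ge\ (\mu+\sigma)^{n-1}\bigl(\mu-(n-1)\sigma\bigr)\,H^n .$$
In particular, $D+F$ is big as soon as $D\cdot H^{n-1}>0$ and
$$(D^2\cdot H^{n-2})\,H^n\ >\ \frac{n(n-2)}{(n-1)^2}\,(D\cdot H^{n-1})^2 .$$
\end{theorem}

\begin{remark}
For $n=2$ the lower bound equals $D^2$. It is attained in every dimension, the constant $n-1$ is optimal, and already for $n=3$ the divisor $F$ cannot be omitted (Examples \ref{ex:sharp} and \ref{ex:F}).
\end{remark}

Thus subvarieties of codimension at least two never obstruct bigness in this range. In the absence of exceptional divisors, the effective cone is round up to a factor which does not depend on $\rho$.

\begin{corollary}\label{cor:round}
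Suppose that $G^2\cdot H^{n-2}\ge 0$ for every prime divisor $G$. Then
$$\{\mu\ge (n-1)\sigma\}\ \subset\ \Eff(X)\ \subset\ \{\mu\ge\sigma\}.$$
If $n\ge 3$, then $\Eff(X)$ has at least $\exp\bigl(\frac{\rho-1}{2(n-1)^2}\bigr)$ extremal rays.
\end{corollary}

We now turn to an automorphism $f$ of $X$. Let $\theta_1,\dots,\theta_r$ be nef eigenvectors of $f^*$, and let $D=\sum\theta_i$. Let $V\subset N^1(X)$ be the smallest subspace defined over $\Q$ which contains all the $\theta_i$. It is $f^*$-stable. Fix a very ample divisor $A$. For a subvariety $Z$ of dimension $e$, consider the condition
\begin{equation}\tag{$*_Z$}
D^j\cdot A^{e-j}\cdot Z=0\ \Longrightarrow\ v^j\cdot A^{e-j}\cdot Z=0\ \text{ for all } v\in V\qquad(1\le j\le e).
\end{equation}

\begin{theorem}\label{thm:fibration}
Assume that $f$ has only finitely many periodic prime divisors, and that $(*_Z)$ holds for $Z=X$ and for each of these divisors.

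1) A neighbourhood of $D$ in $V$ consists of pseudo-effective classes.

2) If $K_X\equiv 0$, then there is an $f$-equivariant morphism $\pi:X\to B$ with connected fibres onto a normal projective variety, such that $V\subset\pi^*N^1(B)$ and $D$ is the pull-back of an ample class.
\end{theorem}

Conversely, the existence of such a $\pi$ implies $(*_Z)$ for every $Z$, so the criterion in 2) is necessary and sufficient. The finiteness assumption holds when $f$ preserves no non-constant rational function \cite{Ca10}, for instance when it has a Zariski dense orbit.

Let $\tau$ be a Salem number. We say that an $f^*$-stable lattice $\Lambda$ of integral classes in $N^1(X)$ is a {\it Salem lattice of surface type} for $\tau$ if $f^*|\Lambda$ has the minimal polynomial of $\tau$ as characteristic polynomial, the eigenlines for $\tau^{\pm1}$ are spanned by nef classes, and $v^3$ is numerically trivial for every $v\in\Lambda$.

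\begin{corollary}\label{cor:Lehmer}
Suppose that $K_X\equiv 0$ and that $f$ has only finitely many periodic prime divisors. Then every Salem lattice of surface type is pulled back, over $\Q$, by an $f$-equivariant morphism onto a surface. Its Salem number satisfies $\tau\ge\lambda_{10}$, whatever the dimension of $X$ and the degree of $\tau$.
\end{corollary}

Part 2) of Theorem \ref{thm:fibration} and Corollary \ref{cor:Lehmer} use the generalised abundance theorem of the preprint \cite{OA26}, which is recalled in Section \ref{sect:CY}. That theorem needs a rational nef class, and our contribution is to produce one. All other results rely only on published work.

The proof of Theorem \ref{thm:main} has three steps. First, Zariski's algorithm \cite{Za62}, applied to the form $q$, splits off $F$ and leaves a class which pairs non-negatively with all divisors. Second, we prove that such a class becomes nef on a very general surface section of large degree (Theorem \ref{thm:restriction}). This is the main new point. Its proof borrows the infinitesimal idea behind the Grauert--M\"ulich theorem and Flenner's restriction theorem \cite{Fl84}. Third, we show that nefness on one surface section suffices for Siu's inequality.

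These results do not settle the minimum entropy problem in higher dimension, which motivated them. We leave the following questions open.

\begin{question}
Is the entropy of every automorphism of a smooth projective variety the logarithm of a Mahler measure? If so, Lehmer's conjecture would give a lower bound for positive entropies independent of the dimension.
\end{question}

\begin{question}
Does Theorem \ref{thm:main} hold in positive characteristic, or for $(1,1)$-classes on compact K\"ahler manifolds?
\end{question}

\section{Zariski decomposition for the form $q$}

In this section, we fix an ample class $H$ and adapt Zariski's construction to $q$.

The form $q$ has signature $(1,\rho-1)$ and $q(H,H)=1$. We abbreviate $q(v,v)$ to $q(v)$. Write $v=\mu(v)H+v_0$. Then $\sigma(v)$ is the length of $v_0$ in the Euclidean space $(H^\perp,-q)$, so
\begin{equation}\label{eq:CS}
|q(v,w)-\mu(v)\mu(w)|\le\sigma(v)\sigma(w).
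\end{equation}
The {\it positive cone} is $\sP=\{\mu>\sigma\}$. By (\ref{eq:CS}), we have $q(v,w)>0$ for $v\in\sP$ and $w\in\overline\sP\setminus\{0\}$. The function $\mu$ is positive on $\Eff(X)\setminus\{0\}$, and $q(G,G')\ge0$ for distinct prime divisors $G$ and $G'$.

\begin{definition}
A class $P\in\overline\sP$ is {\it $H$-nef} if $q(P,G)\ge0$ for every prime divisor $G$.
\end{definition}

An $H$-nef class is not assumed to be nef, or even pseudo-effective.

\begin{lemma}\label{lem:Zariski}
Every $B\in\overline\sP$ can be written as $B=P+F$, where $P$ is $H$-nef, $F$ is $H$-exceptional, and $q(P,G)=0$ for every component $G$ of $F$.
\end{lemma}

\begin{proof}
For an $\R$-divisor $Z$, we write $Z=Z_+-Z_-$ with $Z_\pm$ effective and without common component. Thus $q(Z_+,Z_-)\ge0$.

Let $Q\in\sP$, and let $\Sigma$ be a finite set of prime divisors with $q(Q,G)\le0$ for all $G\in\Sigma$. A non-zero effective divisor supported on $\Sigma$ has $\mu>0$ and cannot lie in $\overline\sP$, so its square is negative. Hence $q(Z)\le q(Z_+)+q(Z_-)<0$ for every $Z\ne0$ supported on $\Sigma$. So $\Sigma$ is negative definite, and $|\Sigma|<\rho$.

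Suppose first that $B\in\sP$. Start with $P=B$ and $\Sigma=\emptyset$. Assume inductively that $P\in\sP$ is orthogonal to $\Sigma$, and that $B-P$ is effective and supported on $\Sigma$. If $q(P,G)<0$ for some prime divisor $G$, then $\Sigma'=\Sigma\cup\{G\}$ is negative definite. Let $Z$ be the divisor supported on $\Sigma'$ such that $P-Z$ is orthogonal to $\Sigma'$. Since
$$0\ge q(P,Z_-)=q(Z,Z_-)\ge -q(Z_-),$$
the divisor $Z$ is effective. For $0\le s\le1$ we have $q(P-sZ)=q(P)-(2s-s^2)q(Z)>0$, so $P-Z\in\sP$. Replace $(P,\Sigma)$ by $(P-Z,\Sigma')$. The process stops after fewer than $\rho$ steps and gives the decomposition.

The divisor $F$ is minimal: if $F'\ge0$ and $B-F'$ is $H$-nef, then $F\le F'$. Indeed, for $Z=F-F'$ we have $q(Z_+)\ge q(Z,Z_+)=q(B-F',Z_+)\ge0$, and therefore $Z_+=0$.

For $B\in\overline\sP$, decompose $B+\varepsilon H=P_\varepsilon+F_\varepsilon$. By minimality, $F_\varepsilon$ increases as $\varepsilon$ decreases to $0$. Its support stabilizes, and $\mu(F_\varepsilon)\le\mu(B)+\varepsilon$. The limit is the required $F$.
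\end{proof}

\section{A restriction theorem}

In this section, we show that $H$-nefness on $X$ implies ordinary nefness on suitable surfaces.

\begin{theorem}\label{thm:restriction}
Let $X\subset\PP^N$ have dimension $n\ge3$ and hyperplane class $H$. Let $L$ be a Cartier divisor whose class lies in $\sP$ and is $H$-nef. Then for all large $d$, the divisor $L$ is nef on the intersection of $X$ with $n-2$ very general hypersurfaces of degree $d$.
\end{theorem}

\begin{proof}
We first choose $d$. The closed cone $\{x\,|\ q(L,x)\le0\le\mu(x)\}$ meets $\overline\sP$ only at $0$, so $q$ is negative on its non-zero elements. Hence the set
$$\Xi=\{x\in N^1(X)\,|\ q(L,x)\le0\le\mu(x),\ \ q(x)\ge-\mu(x)\}$$
is bounded. Take $d$ so large that $dH-x$ is ample for all $x\in\Xi$.

Let $W$ be the space of forms of degree $d$ on $\PP^N$, and let
$$M={\rm Ker}\bigl(W\otimes\sO_X\to\sO_X(dH)\bigr).$$
The bundle $M(H)$ is globally generated. Indeed, the sections $gx_i\otimes x_j-gx_j\otimes x_i$, with $g$ of degree $d-1$, span at each point the forms vanishing there. Put $T=W^{n-2}$ and
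$$\sS=\{(x,t)\in X\times T\,|\ t_1(x)=\dots=t_{n-2}(x)=0\}.$$
The projection $p:\sS\to X$ is the total space of the vector bundle $M^{\oplus(n-2)}$. The general fibre $S_t$ of $\sS\to T$ is a smooth surface.

Suppose that the conclusion fails. The relative Hilbert scheme has countably many components, so the geometric generic fibre of $\sS\to T$ contains an integral curve of negative $L$-degree. Let $\sN\subset\sS$ be the closure of its image. This is a prime divisor, and its general fibre $C\subset S_t$ is a reduced curve with $L\cdot C<0$. Since $p$ is a vector bundle, $\sN$ is the zero divisor of a section $\Phi$ of $p^*\sO_X(E)$, for some divisor $E$ on $X$. Then $C\sim E|_{S_t}$, whence
\begin{equation}\label{eq:E}
q(L,E)<0<\mu(E).
\end{equation}
As $L$ is $H$-nef, it follows that $H^0(X,E)=0$.

Differentiation of $\Phi$ along the fibres of $p$ gives a homomorphism
$$\partial\Phi:\ p^*M^{\oplus(n-2)}\longrightarrow p^*\sO_X(E).$$
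We claim that it does not vanish identically on $\sN$. Locally over $X$, the section $\Phi$ is a polynomial in the fibre coordinates which generates the ideal of $\sN$. If its partial derivatives vanished on $\sN$, they would be multiples of $\Phi$ of smaller degree, hence zero. Then $\Phi$ would be constant on the fibres of $p$, contrary to $H^0(X,E)=0$. This proves the claim.

Since $\sN$ is irreducible, $\partial\Phi$ has only finitely many zeros on the general fibre $C$. So each component $C_i$ of $C$ carries a non-zero map $M|_{C_i}\to\sO_{C_i}(E)$. Global generation of $M(H)$ gives $(E+H)\cdot C_i\ge0$. Summing over $i$, we get $q(E)\ge-\mu(E)$. Together with (\ref{eq:E}), this says that $E\in\Xi$.

Therefore $jdH-E$ is ample for $j\ge1$. By Kodaira vanishing, $H^j(X,E-jdH)=0$ for $1\le j\le n-2$. The Koszul resolution of $S_t$ now shows that $H^0(X,E)\to H^0(S_t,E)$ is surjective. The target contains the section defining $C$, while the source is zero. This is a contradiction.
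\end{proof}

\section{The Riemann--Roch inequality}

In this section, we extend Siu's inequality to $H$-nef classes, and we deduce Theorem \ref{thm:main} and Corollary \ref{cor:round}.

\begin{theorem}\label{thm:Siu}
Let $H\in N^1(X)$ be ample and let $P$ be $H$-nef. Then for all $t>0$,
$$\vol(tH-P)\ \ge\ t^nH^n-nt^{n-1}P\cdot H^{n-1}.$$
In particular, $tH-P$ is pseudo-effective for $t\ge n\mu(P)$.
\end{theorem}

\begin{proof}
Both sides are continuous in $(t,H,P)$. After replacing $P$ by $P+\varepsilon H$, we may assume that $P\in\sP$ and that $q(P,\cdot)$ is positive on $\Eff(X)\setminus\{0\}$. These conditions are open in $(H,P)$, so we may also assume that $t$, $H$ and $P$ are rational. The statement for all $t$ is unchanged when $H$ or $P$ is rescaled. Thus, by Theorem \ref{thm:restriction}, we may assume that $P$ is Cartier, that $H$ is very ample, and that there is a chain of smooth varieties
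$$X=X_n\supset X_{n-1}\supset\dots\supset X_1,\qquad X_{j-1}\in\bigl|H|_{X_j}\bigr|,$$
with $P|_{X_2}$ nef and big. For $n=2$ the last condition holds by definition.

Fix $m\ge1$. We claim that
\begin{equation}\label{eq:vanishing}
H^1(X_j,-mP-sH)=0\qquad(j\ge2,\ s\ge0).
\end{equation}
For $j=2$ this is the Kawamata--Viehweg vanishing theorem. For $j\ge3$, the case $j-1$ shows that $H^1(X_j,-mP-(s+1)H)\to H^1(X_j,-mP-sH)$ is surjective. These groups vanish for large $s$, by Serre duality and Serre vanishing. The claim follows.

Put $\varphi_j(s)=h^0(X_j,sH-mP)-h^1(X_j,sH-mP)$. The first six terms of the cohomology sequence for restriction to $X_{j-1}$ give
$$\varphi_j(s)-\varphi_j(s-1)\ \ge\ \varphi_{j-1}(s).$$
By (\ref{eq:vanishing}) we have $\varphi_j(0)\ge0$ for $j\ge2$. Hence $\varphi_j(s)\ge\sum_{i=1}^s\varphi_{j-1}(i)$ for $s\ge1$. On the curve $X_1$, Riemann--Roch reads
$$\varphi_1(s)=sH^n-mP\cdot H^{n-1}+\chi(\sO_{X_1}).$$
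Summing $n-1$ times, we obtain
$$h^0(X,sH-mP)\ge\binom{s+n-1}{n}H^n-\binom{s+n-2}{n-1}\bigl(mP\cdot H^{n-1}-\chi(\sO_{X_1})\bigr).$$
Take $s=tm$, multiply by $n!/m^n$, and let $m\to\infty$ through sufficiently divisible integers.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:main}}]
We may assume $D\ne0$, so that $t:=\mu+\sigma>0$. The class $B=tH-D$ satisfies $\mu(B)=\sigma(B)=\sigma$, and hence lies in $\overline\sP$. Write $B=P+F$ as in Lemma \ref{lem:Zariski}. Then $0\le\mu(P)=\sigma-\mu(F)\le\sigma$ and $D+F=tH-P$. Theorem \ref{thm:Siu} gives
$$\vol(D+F)\ge t^{n-1}(t-n\sigma)H^n,$$
which is the asserted bound. The numerical conditions in the last assertion are equivalent to $\mu>(n-1)\sigma$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:round}}]
Every prime divisor lies in $\overline\sP$, which gives the second inclusion. The only $H$-exceptional divisor is $0$, so Theorem \ref{thm:main} gives the first.

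The slice $\Eff(X)\cap\{\mu=1\}$, translated to $H^\perp$, therefore lies between the balls of radii $\delta=1/(n-1)$ and $1$. For every unit vector $u$, some extreme point $x$ of the slice satisfies $\langle u,x\rangle\ge\delta$. So the unit sphere is covered by caps, one for each extremal ray. Each cap has normalized measure at most $e^{-(\rho-1)\delta^2/2}$ by \cite[Lemma 2.2]{Ba97}.
\end{proof}

\begin{example}\label{ex:sharp}
Let $X=\PP^1\times\PP^{n-1}$, $H=\sO(1,1)$ and $D=\sO(t-1,t)$. Then $H^n=n$, $\mu=t-1/n$ and $\sigma=1/n$, and necessarily $F=0$. For $t\ge1$ we have $\vol(D)=nt^{n-1}(t-1)$, so equality holds in Theorem \ref{thm:main}. For $t<1$, that is, for $\mu<(n-1)\sigma$, the class $D$ is not pseudo-effective.
\end{example}

\begin{example}\label{ex:F}
Let $X$ be the blow-up of $\PP^3$ at a point, with exceptional divisor $E$ and hyperplane class $L$. Take $H=L-\varepsilon E$ and $D=H-2E$. Then $\mu\to1$ and $\sigma\to0$ as $\varepsilon\to0$. However, $D\cdot(L-E)^2<0$, so $D$ is not pseudo-effective.
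\end{example}

\section{Automorphisms and obstructing divisors}

In this section, we show that in the presence of an automorphism $f$ only periodic divisors can seriously obstruct $H$-nefness. We then prove Theorem \ref{thm:fibration} 1). Since $H$ now varies, we indicate it by a subscript.

Put $\|v\|_H=(\mu_H(v)^2+\sigma_H(v)^2)^{1/2}$. By (\ref{eq:CS}), $|q_H(v,w)|\le\|v\|_H\|w\|_H$. We call two ample classes $H$ and $H'$ {\it $c$-comparable} if $cH-H'$ and $cH'-H$ are nef. Comparisons of the following kind appear in the work of Dang and Favre \cite{DF21}. A proof is given in Appendix \ref{app}.

\begin{lemma}\label{lem:compare}
If $H$ and $H'$ are $c$-comparable, then $\|v\|_{H'}\le C\|v\|_H$ for all $v$, where $C$ depends only on $n$ and $c$.
\end{lemma}

Let $\sA_c$ be the set of ample classes $H$ which are $c$-comparable with $f^*H$. It may contain classes arbitrarily close to the boundary of the nef cone, and the point of the next theorem is its uniformity.

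\begin{theorem}\label{thm:periodic}
For every $c\ge1$ there is $\kappa\ge1$ such that
$$\|G\|_H\le\kappa\,\mu_H(G)$$
for all $H\in\sA_c$ and all prime divisors $G$ which are not $f$-periodic.
\end{theorem}

\begin{proof}
Put $r_H(G)=\|G\|_H/\mu_H(G)$. If $r_H(G)\ge3$, then $\sigma_H(G)\ge2\mu_H(G)$. In this case, let $u_G$ be the unit vector in the direction of the projection of $G$ to $H^\perp$. For two distinct such divisors, $q_H(G,G')\ge0$ gives
$$\langle u_G,u_{G'}\rangle\le\frac{\mu_H(G)\,\mu_H(G')}{\sigma_H(G)\,\sigma_H(G')}\le\frac14 .$$
So these unit vectors are at mutual distance at least $1$. Comparing volumes of balls, we see that at most $m:=3^\rho$ prime divisors satisfy $r_H(G)\ge3$.

The functions $\mu_H$ and $\mu_{f^*H}$ agree on effective divisors up to a factor $c^{2n-1}$. With Lemma \ref{lem:compare}, this gives a constant $C_1\ge1$, depending only on $n$ and $c$, such that
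$$r_H(G)=r_{f^*H}(f^*G)\le C_1\,r_H(f^*G)$$
for all $G$. Take $\kappa=3C_1^m$. If $r_H(G)>\kappa$, then $r_H\ge3$ on each of $G,f^*G,\dots,(f^m)^*G$. Two of these $m+1$ divisors coincide, so $G$ is periodic.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:fibration} 1)}]
Put $H=D+\eta A$ with $0<\eta\le1$. The $\theta_i$ are nef eigenvectors with positive eigenvalues, so all these classes $H$ lie in one set $\sA_c$. Let $v$ run through a fixed bounded neighbourhood of $0$ in $V$. All constants below are independent of $v$ and $\eta$.

Let $Z$ be $X$ or a periodic prime divisor, of dimension $e$. Let $\nu$ be the largest $j$ with $D^j\cdot A^{e-j}\cdot Z>0$. Then $H^e\cdot Z$ is at least a positive constant times $\eta^{e-\nu}$. By $(*_Z)$ and polarization, $v_1\cdots v_j\cdot A^{e-j}\cdot Z=0$ whenever $j>\nu$ and $v_1,\dots,v_j\in V$. Expanding in $\eta$, we find
\begin{equation}\label{eq:bounded}
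|v^i\cdot H^{e-i}\cdot Z|\le C\,H^e\cdot Z\qquad(1\le i\le e).
\end{equation}
One constant $C$ works for all $Z$, as there are finitely many of them.

For $Z=X$, the estimate (\ref{eq:bounded}) gives $\|v\|_H\le C_2$. For a periodic prime divisor $G$, it gives $|q_H(v,G)|\le C\mu_H(G)$. For any other prime divisor $G$, Theorem \ref{thm:periodic} gives
$$|q_H(v,G)|\le\|v\|_H\|G\|_H\le C_2\kappa\,\mu_H(G).$$
Put $s=\max(C,2C_2\kappa)$. Then $P=sH-v$ is $H$-nef and $\mu_H(P)\le2s$. By Theorem \ref{thm:Siu}, the class
$$2nsH-P=(2n-1)sH+v$$
is pseudo-effective. Letting $\eta\to0$, we conclude that $(2n-1)sD+v$ is pseudo-effective.
\end{proof}

\section{Calabi--Yau manifolds and the Lehmer number}\label{sect:CY}

In this section, we assume $K_X\equiv0$, and we prove Theorem \ref{thm:fibration} 2) and Corollary \ref{cor:Lehmer}. We use two results from minimal model theory.

\smallskip
(a) {\it The cone theorem with the length bound} (\cite{Ka91}, and \cite[Theorem 1.1]{Fu11} for real boundaries). If $(X,\Delta)$ is klt and $K_X+\Delta$ is not nef, then there is a $(K_X+\Delta)$-negative extremal ray. Every such ray contains a curve $R$ with $-(K_X+\Delta)\cdot R\le2n$.

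\smallskip
(b) {\it Generalised abundance} (\cite[Corollary 1.2]{OA26}). If $K_X\equiv0$, then every nef $\Q$-divisor on $X$ is numerically equivalent to a semiample one.

\begin{lemma}\label{lem:nef}
If a neighbourhood of $D$ in $V$ consists of pseudo-effective classes, then a smaller one consists of nef classes.
\end{lemma}

\begin{proof}
Fix a norm on $V$ and a closed ball $U\subset V\cap\Eff(X)$ with centre $D$ and radius $2\delta$. For $w\in U$ and $0<\eta\le1$, the class $w+\eta A$ is represented by an effective $\R$-divisor $\Delta$. Its multiplicity at any point is at most $\Delta\cdot A^{n-1}$, which is bounded. So $(X,\varepsilon\Delta)$ is klt for some $\varepsilon>0$ independent of $w$ and $\eta$.

Suppose that $w\in V$ is not nef and $|w-D|\le\delta$. By (a), it is negative on an extremal ray. Let $R$ be a curve of least $A$-degree in this ray. If $w'\in U$ is negative on $R$, apply the length bound to $w'+\eta A$ and let $\eta\to0$. By the minimality of $R$, we get $w'\cdot R\ge-2n/\varepsilon$.

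Thus the linear form $\ell(v)=v\cdot R$ on $V$ is negative at $w$, and it is at least $-2n/\varepsilon$ on the ball of radius $\delta$ about $w$. Its norm is therefore at most $2n/(\varepsilon\delta)$. Since $\ell$ is integral on a fixed lattice spanning $V$, it belongs to a finite set independent of $w$.

Each of these forms $\ell$ satisfies $\ell(D)>0$. Otherwise $\ell(\theta_i)=0$ for all $i$, because the $\theta_i$ are nef, and ${\rm Ker}(\ell)$ would contradict the minimality of $V$. So all these forms are positive near $D$, and no $w$ close enough to $D$ can fail to be nef.
\end{proof}

\begin{proof}[{\bf Proof of Theorem \ref{thm:fibration} 2)}]
By part 1) and Lemma \ref{lem:nef}, we can write $D=\sum a_iL_i$ with $a_i>0$, where the $L_i$ are rational nef classes spanning $V$. By (b), we may represent them by semiample $\Q$-divisors. Let $\pi:X\to B$ be the fibration defined by $\sum L_i$. Each $L_i$ is the pull-back of a nef class on $B$, and the sum of these classes is ample. Hence $V\subset\pi^*N^1(B)$, and $D$ is the pull-back of an ample class.

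A curve is contracted by $\pi$ if and only if it is orthogonal to $V$. This property is preserved by $f$ and $f^{-1}$. By the rigidity lemma, $f$ descends to an automorphism of $B$.
\end{proof}

\begin{proof}[{\bf Proof of Corollary \ref{cor:Lehmer}}]
By \cite{Mc07} we may assume $n\ge3$. Let $\theta_\pm\in\Lambda\otimes\R$ be nef eigenvectors for $\tau^{\pm1}$, and put $D=\theta_++\theta_-$. As the characteristic polynomial is irreducible, the smallest rational subspace containing either $\theta_+$ or $\theta_-$ is $V=\Lambda\otimes\R$.

We check $(*_Z)$, where $Z$ is $X$ or a periodic prime divisor. The kernel of the restriction $V\to N^1(Z)$ is defined over $\Q$. If it contains $\theta_+$ or $\theta_-$, it is all of $V$, and $(*_Z)$ holds.

Otherwise, $\theta_+|_Z$ and $\theta_-|_Z$ are eigenvectors of an iterate of $f$ with distinct eigenvalues, so they are not proportional. By the Hodge index theorem on a resolution of $Z$, their product has positive degree with respect to an ample class. The same then holds with respect to the pull-back of $A$, which is nef and big. So $D^j\cdot A^{e-j}\cdot Z>0$ for $j\le2$. For $j\ge3$ we have $v^j\equiv0$ on $V$ by assumption. Hence $(*_Z)$ holds in this case too.

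Theorem \ref{thm:fibration} gives an equivariant fibration $\pi:X\to B$. Since $D^2\not\equiv0$ and $D^3\equiv0$, the base $B$ is a surface. The induced automorphism lifts to the minimal resolution of $B$, and $\tau$ is an eigenvalue of its action on the N\'eron--Severi group. By the Hodge index theorem, this action has at most one eigenvalue outside the unit circle. So $\tau$ is its first dynamical degree, and $\tau\ge\lambda_{10}$ by \cite[Theorem 1.2]{Mc07}.
\end{proof}

\appendix

\section{Proof of Lemma \ref{lem:compare}}\label{app}

Rescale $H$ and $H'$ by the same factor so that $H^n=1$, and assume $\|v\|_H=1$. Let $\mathcal B$ be the set of classes $B$ such that $B-H/3$ and $2H/3-B$ are nef. It is stable under $B\mapsto H-B$. For $0\le j\le n-2$, let $\Omega_j$ stand for any product of $j$ elements of $\mathcal B$ and $n-2-j$ copies of $H$. Each form $(x,y)\mapsto x\cdot y\cdot\Omega_j$ is hyperbolic, and $3^{-n}\le H^2\cdot\Omega_j\le1$.

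We show by induction on $j$ that the three numbers
$$v\cdot H\cdot\Omega_j,\qquad v^2\cdot\Omega_j,\qquad v\cdot B\cdot\Omega_j\quad(B\in\mathcal B)$$
are bounded in terms of $n$. For $j=0$, the first two have absolute value at most $1$. For any $j$, bounds on the first two give a bound on the third, by the Cauchy--Schwarz inequality on the orthogonal complement of $H$.

Assume the claim for some $j<n-2$. Every $v\cdot H\cdot\Omega_{j+1}$ is of the form $v\cdot B\cdot\Omega_j$, so it is bounded. By the Hodge index theorem, every $v^2\cdot\Omega_{j+1}$ is then bounded from above. Write $\Omega_{j+1}=B\cdot\Omega'$ with $B\in\mathcal B$. The identity
$$v^2\cdot B\cdot\Omega'=v^2\cdot H\cdot\Omega'-v^2\cdot(H-B)\cdot\Omega'$$
bounds it from below as well. This completes the induction.

Finally, $B=H/3+H'/(3c)$ lies in $\mathcal B$, and $H'=3cB-cH$. By multilinearity, $v\cdot H'^{\,n-1}$ and $v^2\cdot H'^{\,n-2}$ are bounded in terms of $n$ and $c$. Since $H'^{\,n}\ge c^{-n}$, so is $\|v\|_{H'}^2=2\mu_{H'}(v)^2-q_{H'}(v)$. \qed

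\end{document}
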